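# The Strauss conjecture with inverse-square potentials and obstacles in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical power for small solutions of $\partial_t^2u-\Delta u+a|x|^{-2}u=|u|^p$ in every dimension $n\ge3$, for every $a\ge-(n-2)^2/4$, with no symmetry assumption on the data. We also prove the existence part of the Strauss conjecture in every dimension $n\geq 3$ for convex obstacles, compactly supported nontrapping perturbations of the metric, and potentials with an inverse-square tail. Outside star-shaped obstacles we obtain global weak solutions above the Strauss exponent.

## 1. Introduction

Let $n\ge3$, $r=|x|$ and $\omega=x/r$. We study
$$\partial_t^2u+Pu=N(u),\qquad (u,\partial_tu)|_{t=t_0}=\varepsilon(u_0,u_1),\tag{1}$$
with real, compactly supported data. The nonlinearity $N\in C^1(\mathbb R;\mathbb R)$ satisfies $N(0)=0$ and $|N'(s)|\le C|s|^{p-1}$.

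Let $p_S$ be the positive root of $(n-1)p^2-(n+1)p-2=0$, and let $p_{\rm conf}=\frac{n+3}{n-1}$. For $P=-\Delta$, small solutions are global when $p_S<p\le p_{\rm conf}$ (Georgiev–Lindblad–Sogge [GLS], Tataru [T]). They can blow up when $p\le p_S$; see [Si, YZ] and the references there.

For real $a\in L^\infty(S^{n-1})$, assume that $-\Delta_{S^{n-1}}+a+(n-2)^2/4$ is nonnegative, and write its lowest eigenvalue as $\nu^2$ with $\nu\ge0$. Let $P_a$ be the Friedrichs extension of $-\Delta+a(\omega)r^{-2}$, and set
$$p_*=\max\Big\{p_S,\ 1+\frac4{n+2\nu}\Big\}<p_{\rm conf}.$$

### Previous results

*Inverse-square potentials with constant $a$.*

- Burq, Planchon, Stalker and Tahvildar-Zadeh [BPST] proved global existence for a range of $p\ge p_{\rm conf}$.
- Miao, Zhang and Zheng [MZZ] reached $p>1+\frac{4n}{n^2-1}$ for radial data, and raised the problem of reaching $p_S$.
- Dai, Kubo and Sobajima [DKS] proved blow-up for $p\le p_*$.
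- Dai, Fang and Wang [DFW] proved existence above $p_*$ for radial data. For $\nu<\frac12$ they need $p<\frac{n+1}{n-2-2\nu}$, which misses the threshold for large $n$ and small $\nu$. They list nonradial data and potentials with inverse-square tails as open problems.
- Georgiev and Kubo [GK] reached $p_S$ for nonradial data when $n=3$, for a class of repulsive potentials that includes $a>3/4$.

*Obstacles, metrics and short-range potentials.* Existence above $p_S$ is known for $n=3,4$ [DMSZ, HMSSZ, MW]; see [AMW] for a recent account. These arguments need $p\ge2$, whereas $p_S<2$ for $n\ge5$. To my knowledge, no earlier result reaches $p_S$ for nonradial data in these settings when $n\ge5$.

### New results

**Theorem 1.** Let $P=P_a$, where either $\nu>0$ or $a\equiv-(n-2)^2/4$. Let $(u_0,u_1)\in D(P^{1/2})\times L^2$ have compact support.

1. If $p_*<p<p_{\rm conf}$, then (1) has a unique global solution for all small $\varepsilon$.
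2. If $1<p<p_*$, $N(u)=|u|^p$, $u_0,u_1\ge0$ and $u_1\not\equiv0$, then (1) has no global solution for any $\varepsilon>0$.

Next let $M=\mathbb R^n\setminus\mathcal K$ be connected, where $\mathcal K$ is compact, smooth and possibly empty. Let $P=-\Delta_g+V$ with Dirichlet conditions, and assume the following.

- **(a)** The metric $g$ is smooth on $\overline M$, Euclidean outside a compact set, and nontrapping. The obstacle is strictly geodesically convex.
- **(b)** $V\in C^1(\overline M)$ is real, $V=a(\omega)r^{-2}+o(r^{-2})$ and $\partial_rV=O(r^{-3})$ at infinity, and $\nu>0$.
- **(c)** $\langle Pf,f\rangle\ge c\|\nabla f\|_2^2$ on $H_0^1(M)$ for some $c>0$.

If $V\ge0$, then (c) and $\nu>0$ are automatic, and $p_*=p_S$.

**Theorem 2.** Assume (a)–(c), $p_*<p<p_{\rm conf}$ and $u_0,u_1\in C_c^\infty(M)$. For small $\varepsilon$, (1) has a unique global solution, and it belongs to $C_tH_0^1\cap C_t^1L^2$.

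**Theorem 3.** Let $\mathcal K$ be star-shaped, let $P=-\Delta$ with Dirichlet conditions, let $p_S<p<p_{\rm conf}$, and let $u_0,u_1\in C_c^\infty(M)$. For small $\varepsilon$, (1) has a global distributional solution $u\in L^\infty_{\rm loc}H_0^1$ with $\sup_t\|\nabla_{t,x}u(t)\|_2\lesssim\varepsilon$.

We do not claim uniqueness in Theorem 3. Blow-up results complementing Theorems 2 and 3 are in [ZH, SW] for obstacles, [WY] for metrics, and [LLTW] for potentials. Part 2 of Theorem 1 uses a known method and is included to cover nonconstant $a$.

**Method.** We first extend the weighted Strichartz estimate of [GLS, T] so that both source and solution may be measured in weighted $L^2$ norms. This handles the inverse-square potential. It also reduces the other problems to proving $t^\beta u\in H^1_{t,x}$ on a bounded spatial region, for some $\beta<1$. That bound costs one derivative of $N$ in Theorem 2 and none in Theorem 3, so it remains available when $p$ is close to $1$.

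## 2. Notation and the main linear estimate

Let $\mathcal H^s$ be the Sobolev scale of $1+P$. We have $\mathcal H^1\subset L^q$ for $2\le q<\frac{2n}{n-2}$. If $\nu>0$, this holds because $\mathcal H^1=H_0^1$. If $a\equiv-(n-2)^2/4$, the part of $f\in\mathcal H^1$ with zero spherical means lies in $H^1$. Its radial part is $r^{-(n-2)/2}h$ with $h\in H^1_{\rm rad}(\mathbb R^2)$, and $|h|\lesssim|\log r|^{1/2}$ near $0$, which gives the embedding.

For sources in $L^1_{\rm loc}\mathcal H^{-1}$, Duhamel's formula gives the unique solution of the linear equation in $C_tL^2\cap C^1_t\mathcal H^{-1}$.

By time translation we take $t_0\ge2$ as large as we wish, with the data supported in $r\le t_0-1$. Put
$$\mathcal C=\{t>r\},\qquad\rho=\sqrt{t^2-r^2},\qquad\Lambda=\{t\ge t_0,\ r\le t-1\}.$$
On $\Lambda$ we have $\rho^2\ge t\ge1$. In Theorems 1 and 2, a *solution* is a function that is supported in $\Lambda$, lies in $L^{p+1}_{t,x}$ on bounded time intervals, and satisfies Duhamel's formula.

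For $p_S<p<p_{\rm conf}$ set
$$q=p+1,\qquad b=(n-1)\Big(\frac12-\frac1q\Big),\qquad\sigma=\frac2q-b=\frac{n+1}q-\frac{n-1}2 .$$
Then $\frac{2n}{n-1}<q<q_c:=\frac{2(n+1)}{n-1}$ and $0<\sigma<b<\frac2q<1$. In particular, $H^1\subset L^q$ in dimension $n+1$. Define
$$\beta_c=\sigma\,\frac{p+1}{p-1}=\frac2{p-1}-\frac{n-1}2 .$$
Direct computation shows that $\beta_c<b$ is equivalent to $p>p_S$, and that $\beta_c<\nu+\frac12$ is equivalent to $p>1+\frac4{n+2\nu}$. So for $p>p_*$ we can choose $\beta$ with
$$\beta_c<\beta<\min\{b,\nu+\tfrac12\}.\tag2$$

We use four space-time norms on $\mathcal C$:
$$\|u\|_{X_\beta}=\|\rho^{\beta-\sigma}u\|_q,\qquad \|F\|_{Y_\beta}=\|\rho^{\beta+\sigma}F\|_{q'},$$
$$\|u\|_{Z_\beta}=\|\rho^\beta r^{-1}u\|_2,\qquad \|G\|_{W_\beta}=\|\rho^\beta rG\|_2 .$$
Under (2) we have $\beta+\sigma<p(\beta-\sigma)$. Hölder's inequality then gives, for functions supported in $\Lambda$,
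$$\|N(u)-N(v)\|_{Y_\beta}\lesssim(\|u\|_{X_\beta}+\|v\|_{X_\beta})^{p-1}\|u-v\|_{X_\beta}.\tag3$$

Let $E_a$ be the forward solution operator of $\partial_t^2+P_a$.

**Theorem 4.** Let $0<\beta<\min\{b,\nu+\frac12\}$. If $\nu>0$, then $u=E_a(F+G)$ satisfies
$$\|u\|_{X_\beta}+\|u\|_{Z_\beta}\lesssim\|F\|_{Y_\beta}+\|G\|_{W_\beta}.\tag4$$
If $a\equiv-(n-2)^2/4$, then $\|E_aF\|_{X_\beta}\lesssim\|F\|_{Y_\beta}$.

It suffices to prove this for sources with compact support in $\mathcal C$. By causality, the estimate also holds with all norms restricted to $t\le T$.

Data $(f_0,f_1)$ at time $t_0$, supported in $r\le t_0-1$, add $C(t_0)\|(f_0,f_1)\|_{\mathcal H^1\times L^2}$ to the right side. To see this, let $v$ be the homogeneous solution, and let $\psi(t)$ vanish near $t_0$ and equal $1$ for $t\ge t_0+1$. Then $\psi v=E_a(\psi''v+2\psi'v_t)$, and this source is in $L^2$ with compact support. The remainder $(1-\psi)v$ is controlled by the Sobolev and Hardy inequalities.

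## 3. Proof of Theorem 4

Let $\mathcal C_j=\{2^j\le\rho<2^{j+1}\}$.

**Lemma 5.** Let $A\in\{Y,W\}$ and $B\in\{X,Z\}$. Suppose $\|E_aG\|_{B_{\beta_1}}\lesssim\|G\|_{A_0}$ for $G$ supported in $\mathcal C_0$. Then $E_a:A_\beta\to B_\beta$ is bounded for every $\beta<\beta_1$.

*Proof.* Under $u\mapsto u(\lambda\,\cdot)$ and $G\mapsto\lambda^2G(\lambda\,\cdot)$, all four norms with index $0$ scale by $\lambda^{-(n-1)/2}$. Hence $1_{\mathcal C_j}E_a1_{\mathcal C_k}:A_\beta\to B_\beta$ has norm $O(2^{-(\beta_1-\beta)(j-k)})$. It vanishes for $j<k$ by finite propagation speed. Sum with Young's inequality, using $q'\le2\le q$. ∎

### 3.1 The free equation

Write $(t,x)=e^\tau y$ with $y\in\mathbb H^n$, and put $\tilde u=\rho^{(n-1)/2}u$ and $\tilde F=\rho^{(n+3)/2}F$. The equation $\Box u=F$ becomes $(\partial_\tau^2+\mathsf D^2)\tilde u=\tilde F$, where $\mathsf D^2=-\Delta_{\mathbb H^n}-(n-1)^2/4$. The norms $X_\beta,Y_\beta,Z_\beta,W_\beta$ become, on $\mathbb R\times\mathbb H^n$,
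$$\|e^{\beta\tau}\tilde u\|_q,\qquad\|e^{\beta\tau}\tilde F\|_{q'},\qquad\|e^{\beta\tau}\tfrac\rho r\tilde u\|_2,\qquad\|e^{\beta\tau}\tfrac r\rho\tilde F\|_2 .\tag5$$
Here $r/\rho$ depends only on $y$.

For $2<q<q_c$, Tataru's dispersive estimate ([T, Theorem 3]; see also [WZ]) gives
$$\|\mathsf D^{-1}\sin\tau\mathsf D\|_{L^{q'}\to L^q}\lesssim(1+\tau)^{2/q}(\sinh\tau)^{-b},\qquad\tau>0 .$$
For $\beta<b$, the right side times $e^{\beta\tau}$ lies in $L^{q/2}(0,\infty)$. Young's inequality yields the known bound
$$E_0:Y_\beta\to X_\beta\qquad(\beta<b).\tag6$$

**Lemma 6.** If $G$ is supported in $\mathbb R\times\{r\le1\}$ and $\gamma<b-\frac1q$, then $\|\langle x\rangle^\gamma E_0G\|_{L^q(\mathbb R^{1+n})}\lesssim\|G\|_2$.

*Proof.* We may assume $G\in C_c^\infty$. Put $u=E_0G$. The classical local energy estimate gives $\|u\|_{H^1(\mathbb R\times\{r\le2\})}\lesssim\|G\|_2$.

Take the Fourier transform in $t$ and expand in spherical harmonics. For $r>1$, each coefficient is a multiple of $r^{-(n-2)/2}H_\mu(|\lambda|r)$, where $H_\mu$ is a Hankel function of order $\mu\ge\frac{n-2}2\ge\frac12$. For such orders, $s|H_\mu(s)|^2$ is nonincreasing [W, §13.74]. Hence
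$$r^{n-1}\iint|u(t,r\omega)|^2\,d\omega\,dt$$
is nonincreasing for $r>1$. The same holds for $\nabla_{t,x}u$ and $(x_i\partial_j-x_j\partial_i)u$, because these are also forward solutions with sources in $r\le1$.

So for $j\ge1$, the $H^1$ norm of $u$ on $\mathbb R\times[j,j+1]\times S^{n-1}$, with the product metric, is $O(j^{-(n-1)/2}\|G\|_2)$. Sobolev's inequality gives
$$\|u\|_{L^q(\mathbb R\times\{j\le r\le j+1\})}\lesssim j^{-b}\|G\|_2,$$
and also controls the region $r\le1$. Finally, $\sum_j j^{q(\gamma-b)}<\infty$. ∎

**Lemma 7.** For $\beta<b$, the operators $E_0:W_\beta\to X_\beta$ and $E_0:Y_\beta\to Z_\beta$ are bounded.

*Proof.* In the variables of (5), $E_0$ is convolution in $\tau$ with the self-adjoint operators $1_{\tau>0}\mathsf D^{-1}\sin\tau\mathsf D$. So the second bound follows from the first by duality and the reflection $\tau\mapsto-\tau$.

For the first bound, Lemma 5 lets us assume that $\sigma<\beta<b$ and that $G$ is supported in $\mathcal C_0$. Put $\gamma=(\beta-\sigma)/2$, so that $0<\gamma<b-\frac1q$.

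*The part of $G$ in $r\ge1$.* Define $k$ by $\frac1k=\frac12-\frac1q$, so $k>n+1$. The set $\mathcal C_0\cap\{r\sim R\}$ has measure $O(R^{n-1})$, so $r^{-1}\in L^k(\mathcal C_0\cap\{r\ge1\})$. Thus $\|G\|_{q'}\lesssim\|rG\|_2$, and (6) applies.

*The part of $G$ in $r\le1$.* This part is supported in $1\le t\le3$. Split it into pieces $G_R$ supported in $R/2<r\le R$, with $R\le1$ dyadic. Rescaling Lemma 6 gives
$$\|\langle x/R\rangle^\gamma E_0G_R\|_q\lesssim R^\sigma\|rG_R\|_2 .$$
Where $t-r\le8$ we have $\rho^{2\gamma}\lesssim\langle x/R\rangle^\gamma$. Since $\sigma>0$, summing in $R$ proves the estimate on that region.

Where $t-r\ge8$, the explicit fundamental solution gives
$$|E_0G|\lesssim\rho^{-(n-1)}\|G\|_1\lesssim\rho^{-(n-1)}\|rG\|_2 .$$
The function $\rho^{2\gamma-(n-1)}$ lies in $L^q(\{t-r\ge8\})$, because $q(\gamma-\frac{n-1}2)<-n$. ∎

### 3.2 An $L^2$ estimate with the potential

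Expand in eigenfunctions of $-\Delta_{S^{n-1}}+a+(n-2)^2/4$, with eigenvalues $\mu^2$ where $\mu\ge\nu$. After conjugation by $r^{(n-1)/2}$, the operator $\partial_t^2+P_a$ acts on each mode as $\partial_t^2-\partial_r^2+(\mu^2-\frac14)r^{-2}$.

The forward kernel of this operator with respect to $dt'dr'$ is $1_{t>t'}K_\mu(z)$ (see [CT] and [W, §13.46]), where
$$z=\frac{r^2+r'^2-(t-t')^2}{2rr'}$$
and
$$\pi\sqrt2\,K_\mu(z)=\begin{cases}0,&z>1,\\[2pt] \displaystyle\int_0^{\arccos z}\frac{\cos\mu\theta}{\sqrt{\cos\theta-z}}\,d\theta,&|z|<1,\\[8pt] \displaystyle\cos(\pi\mu)\int_{\operatorname{arccosh}(-z)}^\infty\frac{e^{-\mu\theta}}{\sqrt{\cosh\theta+z}}\,d\theta,&z<-1.\end{cases}$$
Bound $|\cos\mu\theta|$ and $|\cos\pi\mu|$ by $1$, and $e^{-\mu\theta}$ by $e^{-\nu\theta}$. The resulting integrals are $O(1+|\log|1+z||)$ for $-2\le z<1$, and $O(|z|^{-\nu-1/2})$ for $z\le-2$. Therefore, uniformly in $\mu\ge\nu$,
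$$|K_\mu(z)|\lesssim|1+z|^{-m}\qquad\text{for each }0<m\le\nu+\tfrac12 .\tag7$$
With $t=e^\tau\cosh s$ and $r=e^\tau\sinh s$, we have
$$1+z=\frac{(r+r')^2-(t-t')^2}{2rr'}=\frac{\cosh(s+s')-\cosh(\tau-\tau')}{\sinh s\,\sinh s'} .\tag8$$

**Lemma 8.** Let $\nu>0$. Then $E_a:W_\beta\to Z_\beta$ is bounded for $\beta<\min\{1,\nu+\frac12\}$. Moreover,
$$\sup_{\operatorname{Im}\lambda>0}\|r^{-1}(P_a-\lambda^2)^{-1}r^{-1}\|_{L^2\to L^2}<\infty .\tag9$$

*Proof.* By Lemma 5 we may assume $\frac12\le\beta<m<\min\{1,\nu+\frac12\}$. Let $k=|1+z|^{-m}$, and let $d\Sigma=r^{-2}dt\,dr$ on $\{t>r>0\}$. By (7) and orthogonality of the modes, it suffices to show that the kernel $k$, integrated against $d\Sigma'$, defines a bounded operator on $L^2(\rho^{2\beta}d\Sigma)$.

Since $\frac12<m<1$,
$$\int_{\mathbb R}k\,dt'=C(rr')^m(r+r')^{1-2m}.$$
Since $1-m<\beta<m$, it follows that
$$\int k\,r'^\beta\,d\Sigma'\le C\int_0^\infty(rr')^m(r+r')^{1-2m}r'^{\beta-2}dr'=C'r^\beta .\tag{10}$$
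The inversion $\tau\mapsto-\tau$ preserves $d\Sigma=\sinh^{-2}s\,d\tau\,ds$, and it preserves $k$ by (8). It sends $r$ to $h:=r/\rho^2$. So (10) also gives $\int k\,h'^\beta d\Sigma'\lesssim h^\beta$, where $h'=h(t',r')$. By Cauchy–Schwarz,
$$\Big|\int kf\,d\Sigma'\Big|^2\lesssim h^\beta\int k\,|f|^2h'^{-\beta}\,d\Sigma' .$$
Multiply by $\rho^{2\beta}$, integrate, and use (10) with the variables exchanged. The result is at most $C\int|f|^2\rho^{2\beta}d\Sigma$, as required.

The resolvent is the Laplace transform of the forward kernel. On each mode its kernel is therefore $O((rr')^m(r+r')^{1-2m})$. Schur's test with the last equality in (10) gives (9). ∎

### 3.3 Conclusion

Suppose $\nu>0$, and put $V_a=ar^{-2}$ and $u^0=E_0(F+G)$. Multiplication by $V_a$ maps $Z_\beta$ to $W_\beta$. For smooth compactly supported sources, Hardy's inequality and uniqueness for the linear equations give
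$$u=u^0-E_a(V_au^0),\qquad u=u^0-E_0(V_au).$$
This use of Duhamel's formula follows [RS, BPST].

By (6), Lemma 7, and Lemma 8 with $a=0$, the function $u^0$ satisfies (4). The first identity and Lemma 8 then bound $\|u\|_{Z_\beta}$. The second identity and Lemma 7 bound $\|u\|_{X_\beta}$. General sources follow by density.

Now let $a\equiv-(n-2)^2/4$. Spherical averaging is bounded on $Y_\beta$ and commutes with $E_0$, $E_a$ and $V_a$. On functions with zero spherical means, all modes have $\mu\ge\sqrt{n-1}$, so the preceding proof applies.

For radial sources, use (7) with $m=\frac12$. In terms of $e^{\beta\tau}(\sinh s)^{(n-1)/q}\tilde u$ and $e^{\beta\tau}(\sinh s)^{(n-1)/q'}\tilde F$, we must bound an operator from $L^{q'}(d\tau\,ds)$ to $L^q(d\tau\,ds)$. By (8), it is a convolution in $\tau$ whose kernel is dominated by
$$1_{\tau>0}\,e^{\beta\tau}(\sinh s\,\sinh s')^{\frac12-b}\,|\cosh(s+s')-\cosh\tau|^{-1/2}.$$
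We have $2<q<4$ and $0<\beta<\frac12$. Hence
$$L(S):=\big\|e^{\beta\tau}|\cosh S-\cosh\tau|^{-1/2}\big\|_{L^{q/2}_\tau(0,\infty)}\lesssim\begin{cases}S^{2/q-1},&S\le1,\\ e^{(\beta-1/2)S},&S\ge1.\end{cases}$$
By Young's inequality in $\tau$ and Hölder's inequality in $s'$, it suffices that
$$\int_0^\infty\!\!\int_0^\infty(\sinh s\,\sinh s')^{q(\frac12-b)}L(s+s')^q\,ds\,ds'<\infty .$$
The integral converges at the axes because $q(\frac12-b)>-1$. It converges at the origin because the integrand is bounded there by a homogeneous function of degree $2-2qb>-2$. It converges at infinity because $\beta<b$. This proves Theorem 4. ∎

## 4. Proof of Theorem 1

**Existence and uniqueness.** Choose $\beta$ as in (2). By Theorem 4 and (3), the Duhamel map is a contraction on the set of functions supported in $\Lambda$ with $\|u\|_{X_\beta}\le C\varepsilon$. If two solutions agree up to time $t_1$, the same estimates on a short interval after $t_1$, where both norms are small, show that they agree there too.

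**Blow-up.** We use the test function method of [YZ]. Let $\varphi>0$ be the angular ground state, and set
$$h_0=r^{\nu-\frac{n-2}2}\varphi,\qquad h_1=r^{-\frac{n-2}2}I_\nu(r)\varphi,\qquad d=\tfrac n2+1+\nu ,$$
where $I_\nu$ is the modified Bessel function. After a radial cutoff at infinity, both functions lie in $D(P_a)$. They satisfy
$$P_ah_0=0,\qquad P_ah_1=-h_1,\qquad h_1/h_0\lesssim e^r\langle r\rangle^{-\nu-1/2}.$$

Suppose $u$ is global, and put $U_j(t)=\int uh_j\,dx$. Then $U_0''=\int|u|^ph_0\,dx$ and $U_1''\ge U_1$. So $U_0\gtrsim t$ and $U_1\gtrsim e^t$ for large $t$. Hölder's inequality on $\{r\le t\}$, applied to $U_0$ and to $U_1$, gives
$$U_0''\gtrsim t^{-(p-1)d}\,U_0^p,\qquad U_0''\gtrsim t^{\,d-1-(n-1)p/2}.$$
Hence $U_0\gtrsim t^A$ with $A=\max\{1,\,d+1-\frac{(n-1)p}2\}$.

Kato's ODE lemma (see [Si, YZ]) states that the first inequality and a lower bound $U_0\gtrsim t^A$ with $A\ge1$ cannot both hold for all large $t$ if $(p-1)(d-A)<2$. This last condition is exactly $p<p_*$. ∎

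## 5. Proof of Theorem 2

Fix $\beta$ as in (2), and put $\alpha=(p-1)(\beta-\sigma)/2$. Then $\alpha>\sigma$. Fix a smooth nonincreasing function $\eta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

### 5.1 Reduction to a bounded region

We use a cutoff argument in the spirit of [SS]. Let $R$ be large, so that $M$ is Euclidean for $r\geq R$. Let $\chi\in C_c^\infty(\{r<2R\})$ equal $1$ for $r\le R$. For $v=(1-\chi)u$,
$$P_av=(1-\chi)Pu+[\Delta,\chi]u-(V-ar^{-2})v .\tag{11}$$
Fix $R$ so large that the last term can be absorbed when we apply (4) or (9).

Suppose $u$ has finite energy and $(\partial_t^2+P)u=F$, with $u$ and $F$ supported in $\Lambda$. Theorem 4 gives, on every interval $[t_0,T]$,
$$\|v\|_{X_\beta}+\|v\|_{Z_\beta}\le C\|(u,u_t)(t_0)\|_{H^1\times L^2}+C_0\|F\|_{Y_\beta}+C_0\|t^\beta(u,\nabla u)\|_{L^2(r\le2R)} .\tag{12}$$
The constant $C_0$ does not depend on $t_0$ or $T$.

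For each small $\delta>0$, a logarithmic cutoff provides $w\in C_c^\infty(\mathbb R^n)$ with
$$0\le w\le1,\qquad w=1\ \text{ for }r\le2R,\qquad|\nabla w|\le\delta/r .$$
By Hardy's inequality, for $f\in H^1_0(M)$,
$$\|f\|_{H^1(r\le2R)}\le C_R\|\nabla(wf)\|_2,\tag{13}$$
where $C_R$ does not depend on $\delta$.

### 5.2 Estimates at the $H^{1/2}$ level

We use two known facts about $P_g=-\Delta_g$ under (a).

The first is the global Strichartz estimate [SS, B, M]:
$$\|e^{it\sqrt{P_g}}f\|_{L^{q_c}(\mathbb R\times M)}\lesssim\|P_g^{1/4}f\|_2 .\tag{14}$$

The second is the nontrapping resolvent bound
$$\|\langle x\rangle^{-1}(P_g-\lambda^2)^{-1}\langle x\rangle^{-1}\|_{L^2\to L^2}\lesssim|\lambda|^{-1}$$
for $\operatorname{Im}\lambda>0$ and $|\lambda|$ large [MS, V, B]. It is often stated with compactly supported cutoffs. The weighted form follows from that one by comparison with the free resolvent outside a ball.

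**Lemma 9.** Let $\mathcal R(\lambda)=\langle x\rangle^{-1}(P-\lambda^2)^{-1}\langle x\rangle^{-1}$. Uniformly for $0<\operatorname{Im}\lambda\le1$,
$$\|\mathcal R(\lambda)\|_{\mathcal H^s\to\mathcal H^s}\lesssim\langle\lambda\rangle^{-1}\quad(|s|\le2),\qquad\|\mathcal R(\lambda)\|_{\mathcal H^{-1/2}\to\mathcal H^{1/2}}\lesssim1 .$$

*Proof.* We begin with $s=0$. For large $|\lambda|$, use the bound for $P_g$ and a Neumann series. For $|\lambda|$ in a compact subset of $(0,\infty)$, use the classical limiting absorption principle for short-range perturbations. It applies because $P\ge0$ and because $P$ has no positive eigenvalues, by Kato's theorem and unique continuation.

For small $|\lambda|$, let $u=(P-\lambda^2)^{-1}f$ and $J=\|\langle x\rangle^{-1}u\|_2$. By (9), (11) and (13),
$$J\le C\big(\|\langle x\rangle f\|_2+\|\nabla(wu)\|_2\big),$$
with $C$ independent of $\delta$. By (c),
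$$\begin{aligned}c\|\nabla(wu)\|_2^2&\le\operatorname{Re}\langle f+\lambda^2u,w^2u\rangle+\|u\nabla w\|_2^2\\&\le\|\langle x\rangle f\|_2\,J+(C_\delta|\lambda|^2+C\delta^2)J^2 .\end{aligned}$$
Choosing first $\delta$ and then $|\lambda|$ small gives $J\lesssim\|\langle x\rangle f\|_2$.

The case $s=2$ follows because $P$ commutes with its resolvent. Duality and interpolation give the other values of $s$.

Finally, pairing $(P-\lambda^2)u=f$ with $\langle x\rangle^{-2}u$ shows that $\mathcal R(\lambda):L^2\to\mathcal H^1$ is uniformly bounded. Interpolating with the dual bound gives the last assertion. ∎

Define
$$\|u\|_{LE}=\|\langle x\rangle^{-1}u\|_{L^2_t\mathcal H^{1/2}}+\|\langle x\rangle^{-1}u_t\|_{L^2_t\mathcal H^{-1/2}} .$$

**Lemma 10.** If $(\partial_t^2+P)u=F+G$ for $t\ge t_0$, with $u,F,G$ supported in $\Lambda$, then
$$\|\rho^{-\alpha}u\|_q+\|u\|_{LE}\lesssim\|(u,u_t)(t_0)\|_{\mathcal H^1\times L^2}+\|\rho^\alpha F\|_{q'}+\|\langle x\rangle G\|_{L^2_t\mathcal H^{-1/2}} .$$

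*Proof.* First let $u=e^{\pm it\sqrt P}f$. Stone's formula, Lemma 9 and Kato's smoothing theorem [K] give
$$\|\langle x\rangle^{-1}u\|_{L^2\mathcal H^{1/2}}\lesssim\|P^{1/4}f\|_2,\qquad\|\langle x\rangle^{-1}u\|_{L^2L^2}\lesssim\|f\|_2 .$$
Commuting with $1+P$ extends the second bound to $\mathcal H^{-2}$, and interpolation extends it to $\mathcal H^{-1/2}$. Applying it to $\sqrt Pf$ gives $\|u\|_{LE}\lesssim\|P^{1/4}f\|_2$. The same bounds hold for $P_g$, which also satisfies (a)–(c).

By (c), Hardy's inequality and interpolation, $\|P^{\pm1/4}f\|_2\sim\|P_g^{\pm1/4}f\|_2$. Write $(\partial_t^2+P_g)u=-Vu$, where $\|\langle x\rangle Vu\|_{L^2L^2}\lesssim\|P^{1/4}f\|_2$. Then (14), the dual smoothing estimate for $P_g$, and the Christ–Kiselev lemma [CK] give
$$\|u\|_{q_c}\lesssim\|P^{1/4}f\|_2 .$$

The zero extension of $u(t)$ satisfies $\|u(t)\|_{\dot H^{1/2}(\mathbb R^n)}\lesssim\|P^{1/4}f\|_2$, by (c) and interpolation. Choose $\epsilon\in(0,1)$ with $\alpha/\sigma\ge1+2\epsilon$. The fractional Hardy inequality on the unit ball gives, after rescaling,
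$$\int_{r<t}(t-r)^{-1+\epsilon}|u|^2dx\lesssim t^\epsilon\|u(t)\|_{\dot H^{1/2}}^2 .$$
On $\Lambda$ we have $\rho^{-2\alpha/\sigma}\le t^{-1-2\epsilon}(t-r)^{-1+\epsilon}$. Since $\frac1q=\frac\sigma2+\frac{1-\sigma}{q_c}$, we conclude that
$$\|\rho^{-\alpha}u\|_{L^q(\Lambda)}\le\|\rho^{-\alpha/\sigma}u\|_{L^2(\Lambda)}^\sigma\|u\|_{q_c}^{1-\sigma}\lesssim\|P^{1/4}f\|_2 .$$

This handles the data, since for compactly supported data $\|P^{1/4}u(t_0)\|_2+\|P^{-1/4}u_t(t_0)\|_2$ is controlled by the $\mathcal H^1\times L^2$ norm.

For the sources, compose the homogeneous bounds with their duals and apply the Christ–Kiselev lemma, using $q'<2<q$. This gives every inhomogeneous bound except the one from $G$ to $LE$. That bound follows directly from Lemma 9 and Plancherel's theorem in $t$. ∎

### 5.3 Decay from one derivative

Choose $\zeta\in C_c^\infty(\mathbb R^n)$ equal to $1$ near $\operatorname{supp}w$. Choose $\tilde\zeta\in C_c^\infty(\{r>R\})$ equal to $1$ near $\operatorname{supp}\nabla\zeta$. Take $t_0$ so large that all cutoffs are supported in $r\le t_0/2$. Then $t/2\le\rho\le t$ on their supports. Put
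$$S=t\partial_t+(1-\zeta)\,x\cdot\nabla,$$
and let $\Gamma$ range over $\{1,\partial_t,S\}$. The use of a scaling field to obtain local decay is in the spirit of [MTT].

**Proposition 11.** Fix $\delta$ sufficiently small. Let $(\partial_t^2+P)u=F$ with data $f_0,f_1\in C_c^\infty(M)$, where $u$ and $F$ are real and supported in $\Lambda$. Suppose
$$\mathcal D:=\|f_0\|_{H^2}+\|f_1\|_{H^1}+\|F(t_0)\|_2+\|F\|_{Y_\beta}+\sum_\Gamma\|\rho^\alpha\Gamma F\|_{q'}<\infty .$$
Then $u\in C_tH_0^1\cap C_t^1L^2$ and
$$\|u\|_{\mathcal X}:=\|u\|_{X_\beta}+\sum_\Gamma\|\rho^{-\alpha}\Gamma u\|_q\lesssim\mathcal D .$$

*Proof.* **Step 1: the time derivative.** Since $F\in W^{1,1}_{\rm loc}\mathcal H^{-1}$, the function $u_t\in C_tL^2\cap C^1_t\mathcal H^{-1}$ solves the equation with source $F_t$ and data $(f_1,F(t_0)-Pf_0)$. Also $Pu=F-u_{tt}\in C_t\mathcal H^{-1}$, so $u\in C_tH_0^1$. Lemma 10 gives
$$\|\rho^{-\alpha}\Gamma u\|_q+\|\Gamma u\|_{LE}\lesssim\mathcal D\tag{15}$$
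for $\Gamma=1$ and $\Gamma=\partial_t$.

**Step 2: the scaling field.** We have $Su\in C_tL^2\cap C_t^1\mathcal H^{-1}$, with data of size $O(\mathcal D)$ in $\mathcal H^1\times L^2$. A direct computation gives
$$\begin{aligned}(\partial_t^2+P)Su={}&SF+2(1-\zeta)F+2\zeta u_{tt}\\&-(1-\zeta)(2V+r\partial_rV)u+[\Delta,\zeta](x\cdot\nabla u).\end{aligned}$$
The first two terms are $O(\mathcal D)$ in the norm $\|\rho^\alpha\cdot\|_{q'}$. The next two are $O(\mathcal D)$ in the norm $\|\langle x\rangle\cdot\|_{L^2\mathcal H^{-1/2}}$, by Step 1 and (b).

For the last term, write
$$(1-\Delta)(\tilde\zeta u)=\tilde\zeta F+H,\qquad H=\tilde\zeta(u-Vu-u_{tt})-[\Delta,\tilde\zeta]u .$$
Step 1 gives $\|H\|_{L^2H^{-1/2}}\lesssim\mathcal D$. The last term equals $B(\tilde\zeta F)+BH$, where $B=[\Delta,\zeta]\,x\cdot\nabla(1-\Delta)^{-1}$. This operator has order zero, so it is bounded on $L^{q'}$ and on $H^{-1/2}$. Its output is supported in $\operatorname{supp}\nabla\zeta$, away from the boundary. Thus the two pieces are $O(\mathcal D)$ in the two source norms of Lemma 10, and (15) holds for $\Gamma=S$.

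On $\operatorname{supp}w$ we have $S=t\partial_t$. Therefore
$$\|wu\|_{L^2_{t,x}}+\|w\,tu_t\|_{L^2_{t,x}}\lesssim\mathcal D .\tag{16}$$

**Step 3: local decay.** For $T\geq t_0$, let $h=t^\beta\eta(t/T)w(x)$ and $I=\|\nabla(hu)\|_{L^2_{t,x}}<\infty$. Multiply the equation by $h^2u$ and integrate by parts. This gives
$$\int\langle P(hu),hu\rangle\,dt=\iint\Big(Fh^2u+|\partial_t(hu)|^2+(|\nabla h|^2-h_t^2)u^2\Big)+O(\mathcal D^2),$$
where the last term comes from $t=t_0$. The left side is at least $cI^2$.

Since $\beta<1$, (16) gives $\|\partial_t(hu)\|_2\lesssim\mathcal D$. The Poincaré inequality and the Sobolev inequality in dimension $n+1$ then give
$$\|hu\|_q\lesssim I+\mathcal D .$$
Since $\|hF\|_{q'}\lesssim\|F\|_{Y_\beta}$, it follows that $\iint|F|h^2|u|\lesssim\mathcal D(I+\mathcal D)$.

On $\operatorname{supp}\nabla w$ we have $u=v$, so
$$\|u\nabla h\|_2\le2\delta\,\|\eta(t/T)v\|_{Z_\beta}.$$
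The function $\eta(t/T)^2$ is an average of the functions $1_{t\le T'}$. Squaring (12), averaging in $T'$ and using (13), we obtain
$$\|\eta(t/T)v\|_{Z_\beta}\le C\mathcal D+C_1I,$$
where $C_1$ does not depend on $\delta$, $t_0$ or $T$.

Combining these bounds,
$$cI^2\le C\mathcal D(I+\mathcal D)+8C_1^2\delta^2I^2 .$$
For small $\delta$ this gives $I\lesssim\mathcal D$, uniformly in $T$. Let $T\to\infty$. The bound on $\|hu\|_q$ controls $\|\chi u\|_{X_\beta}$, and (12) and (13) control $\|(1-\chi)u\|_{X_\beta}$. ∎

### 5.4 The fixed point

Since $2\alpha=(p-1)(\beta-\sigma)$, Hölder's inequality gives
$$\big\|\rho^\alpha|u|^{p-1}f\big\|_{q'}\le\|u\|_{X_\beta}^{p-1}\|\rho^{-\alpha}f\|_q .\tag{17}$$

Let $\mathcal B$ be the set of real $u$ supported in $\Lambda$ with $u(t_0)=\varepsilon u_0$ and $\|u\|_{\mathcal X}\le C_2\varepsilon$. For large $C_2$ it contains the linear solution. By weak compactness, it is complete in the metric $\|\rho^{-\alpha}(u-\tilde u)\|_q$.

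For $u\in\mathcal B$ we have $\Gamma N(u)=N'(u)\Gamma u$ for $\Gamma=\partial_t,S$, and $N(u)(t_0)=N(\varepsilon u_0)$. By (3), (17) and Proposition 11, the Duhamel map sends $u$ to a function of $\mathcal X$ norm at most $C\varepsilon+C(C_2\varepsilon)^p$. So it preserves $\mathcal B$ for large $C_2$ and small $\varepsilon$.

By Lemma 10 and (17), its Lipschitz constant in the chosen metric is $O(\varepsilon^{p-1})$. This proves existence. The same difference estimate on short time intervals proves uniqueness. ∎

## 6. Proof of Theorem 3

Let $\mathcal K\subset\{r<R\}$ be star-shaped about the origin, and take $t_0\ge8R$. The derivation of (12) did not use convexity, so (12) holds here with $a=V=0$. Fix $\beta$ as in (2), and put $\kappa=q(\beta-\sigma)/2$. The inequalities $\beta_c<\beta<b$ give
$$\beta<\kappa<1 .$$

**Approximation.** For $k\ge t_0$, replace $N(u)$ by $N_k(t,u)=\eta(t/k)\,\eta(|u|/k)\,N(u)$. This is globally Lipschitz. The modified problem therefore has a global solution $u\in C_tH^2\cap C_t^1H_0^1$, supported in $\Lambda$. On bounded time intervals it depends continuously on $\varepsilon$ in the energy norm. Put
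$$\Phi(t,u)=\int_0^uN_k(t,s)\,ds,\qquad m(t)=1_{t\le2k}\|u(t)\|_q^q,\qquad A=\|1_{t\le2k}u\|_{X_\beta}.$$
Then $|\Phi|+t|\partial_t\Phi|\lesssim1_{t\le2k}|u|^q$, where $\partial_t$ acts on the first argument. Also $\int t^\kappa m\,dt\le A^q$, because $\rho^2\geq t$. All constants below are independent of $k$.

**Conformal energy.** Let
$$\mathcal E(t)=\int\Big(\tfrac12(t^2+r^2)|\nabla_{t,x}u|^2+2t\,u_t\,x\cdot\nabla u+(n-1)t\,uu_t-\tfrac{n-1}2u^2\Big)dx .$$
For $n\ge3$ one has $\mathcal E\gtrsim\int\big((t-r)^2|\nabla_{t,x}u|^2+u^2\big)dx$, by [H, §6.3] applied to the zero extension of $u$.

In Morawetz's conformal identity, the boundary term has a favourable sign because $\mathcal K$ is star-shaped. Thus
$$\begin{aligned}\mathcal E'&\le\int N_k\big((t^2+r^2)u_t+2t\,x\cdot\nabla u+(n-1)tu\big)dx\\&=\frac d{dt}\int(t^2+r^2)\Phi\,dx+O(t\,m(t)).\end{aligned}$$
Hence $\mathcal E(t)\lesssim\varepsilon^2+t^2m(t)+\int_{t_0}^ts\,m(s)\,ds$. Integrating once more gives
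$$\int_{t_0}^{4T}\mathcal E\,dt\lesssim T\varepsilon^2+T^{2-\kappa}A^q\qquad(T\ge t_0).\tag{18}$$

**Local energy.** We use the multiplier of [St]. Let $f=r/(1+r)$ and $\mathcal M=f\partial_r+\frac{n-1}{2r}f$. Let $U$ have compact support in space-time and vanish on $\partial M$. Integration by parts gives
$$\iint\Box U\,\mathcal MU\ge\iint\Big(\tfrac{f'}2(U_t^2+U_r^2)+\big(\tfrac fr-\tfrac{f'}2\big)(|\nabla U|^2-U_r^2)-\tfrac{n-1}4\Delta\big(\tfrac fr\big)U^2\Big).$$
We have again dropped a nonnegative boundary term. Since $-\Delta(f/r)>0$ for $n\ge3$, the right side controls $\|U\|_{H^1(\mathbb R\times\{r\le2R\})}^2$.

For $T\ge2t_0$, take $U=hu$. Here $h$ is a smooth cutoff at scale $T$, equal to $1$ on $[T,2T]\times\{r\le T/8\}$ and supported in $[T/2,4T]\times\{r\le T/4\}$. On its support, $t-r\sim\rho\sim T$. By Hardy's inequality and (18),
$$\iint\big|[\Box,h]u\big|\,|\mathcal M(hu)|\lesssim T^{-3}\int_{T/2}^{4T}\mathcal E\,dt\lesssim T^{-2}\varepsilon^2+T^{-1-\kappa}A^q .$$
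In the nonlinear term, write $N_k\,\partial_ru=\partial_r[\Phi(t,u)]$ and integrate by parts. This gives
$$\Big|\iint hN_k\,\mathcal M(hu)\Big|\lesssim\iint_{\operatorname{supp}h}1_{t\le2k}|u|^q\lesssim T^{-2\kappa}A^q .$$
Since $\kappa<1$, we conclude that
$$\|u\|^2_{H^1([T,2T]\times\{r\le2R\})}\lesssim T^{-2\kappa}(\varepsilon^2+A^q).$$
The interval $[t_0,2t_0]$ is covered directly by (18). Since $\beta<\kappa$, summing over dyadic $T$ gives
$$\|t^\beta(u,\nabla_{t,x}u)\|_{L^2(r\le2R)}\lesssim\varepsilon+A^{q/2}.$$

**Closing the estimate.** Combine this bound with (12), (3), and the Sobolev inequality on $r\le2R$. We obtain
$$A\le\|u\|_{X_\beta}\lesssim\varepsilon+A^p+A^{q/2}.$$
Both exponents exceed $1$. For fixed $k$, the quantity $A$ is continuous in $\varepsilon$ and vanishes at $\varepsilon=0$. So there is $\varepsilon_0>0$, independent of $k$, such that $\|u\|_{X_\beta}\lesssim\varepsilon$ for $\varepsilon\le\varepsilon_0$.

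**Passage to the limit.** Let $B=\sup_t\|\nabla_{t,x}u(t)\|_2$. It is finite and continuous in $\varepsilon$, because the equation is linear for $t\ge2k$. For $|t-t'|\le1$ we have $\|u(t)-u(t')\|_{H^1}\lesssim B$. Hence
$$\|u(t)\|_q\lesssim\|u\|_{L^q([t,t+1]\times M)}+B\lesssim\varepsilon+B .$$
The energy identity now gives $B^2\lesssim\varepsilon^2+B^q$. By continuity in $\varepsilon$, we get $B\lesssim\varepsilon$.

By the Rellich and Arzelà–Ascoli theorems, a subsequence of the approximate solutions converges in $C([t_0,T];L^q)$ for every $T$. The nonlinear terms then converge in $L^{q'}_{\rm loc}$. The limit is the required global solution. ∎
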